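\documentclass[12pt]{amsart}
\usepackage{amssymb}
\title[Tameness in nonpositive curvature]
{Nonpositively curved open 3-manifolds with indecomposable fundamental group are tame}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{Primary: 57N10; Secondary: 53C20, 57M10, 57M50}
\keywords{open 3-manifold, tame, nonpositive curvature, end reduction, proper plane, flat}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newcommand{\R}{\mathbf{R}}
\newcommand{\HH}{\mathbf{H}^2}
\newcommand{\bd}{\partial}
\newcommand{\Mt}{\widetilde{M}}
\newcommand{\Ft}{\widetilde{F}}
\newcommand{\Gt}{\widetilde{\Gamma}}
\newcommand{\Rt}{\widetilde{R}}
\newcommand{\At}{\widetilde{A}}
\newcommand{\Zt}{\widetilde{Z}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\Hb}{\mathcal{H}}
\newcommand{\Amin}{\mathcal{A}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\inte}{int}
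\DeclareMathOperator{\area}{area}

\begin{document}

\begin{abstract} An open 3-manifold is tame if it is the interior of a compact
3-manifold. It is shown that a complete open 3-manifold of nonpositive sectional
curvature is tame whenever its fundamental group is finitely generated and is not a
free product. No other bound on the curvature is assumed, and both parabolic elements
and flat planes are allowed. This extends Bonahon's tameness theorem for hyperbolic
3-manifolds to nonpositive curvature. It also determines which open 3-manifolds with
such groups carry complete nonpositively curved metrics.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a connected, irreducible, open 3-manifold with finitely generated
fundamental group. Scott \cite{Sc} showed that $M$ has a \textbf{core}, i.e. a compact,
connected, 3-dimensional submanifold whose inclusion induces an isomorphism of
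fundamental groups. One calls $M$ \textbf{tame} if it is homeomorphic to the interior of
a compact 3-manifold. Tameness can fail for very simple groups. For each infinite closed
surface group Myers \cite{My} constructed uncountably many $M$ whose universal covering
spaces are $\R^2$-irreducible Whitehead manifolds. He also proved that, apart from
$\mathbf{Z}$, these are the only non-trivial indecomposable groups for which this can
happen. (A group is \textbf{indecomposable} if it is not a free product of two
non-trivial groups.) Requiring the universal covering space to be $\R^3$ does not restore
tameness, as examples of Scott and Tucker \cite{ST} and of Freedman and Gabai \cite{FG}
show.

The standard geometric reason for a manifold to be covered by $\R^3$ is that it is
\textbf{nonpositively curved}, by which we mean that it has a complete Riemannian metric
with sectional curvature at most zero. Marden \cite{Ma} asked whether constant curvature
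$-1$ forces tameness. Bonahon \cite{Bo} proved this for indecomposable groups, and Agol
\cite{Ag} and Calegari and Gabai \cite{CG} proved it in general. These theorems also hold
when the curvature is pinched between two negative constants; see Canary \cite{Ca}, Agol
\cite{Ag}, and Bowditch \cite{Bow}. The question for nonpositive curvature is Question
2.6 of Belegradek's survey \cite{Be}, where it is listed as open even if the curvature is
at most $-1$ or lies in $[-1,0]$. This paper answers it in Bonahon's case.

\begin{thm} Let $M$ be a connected, nonpositively curved, open 3-manifold. If $\pi_1(M)$
is finitely generated and indecomposable, then $M$ is tame. \end{thm}

As in \cite{My}, the surface groups are the critical case.

\begin{thm} Let $M$ be a connected, orientable, nonpositively curved, open 3-manifold.
If $\pi_1(M)$ is isomorphic to the fundamental group of a closed, orientable surface $F$
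of positive genus, then $M$ is homeomorphic to $F\times\R$. \end{thm}

There are two further consequences.

\begin{thm} \begin{enumerate}
\item Let $M$ be a connected, orientable, nonpositively curved, open 3-manifold with core
$C$. If a component $S$ of $\bd C$ has positive genus and is incompressible in $C$, then
the component of $M-\inte C$ which contains $S$ is homeomorphic to $S\times[0,\infty)$.
\item A connected open 3-manifold with finitely generated, indecomposable fundamental
group admits a complete metric of nonpositive curvature if and only if it is the interior
of a compact, aspherical 3-manifold.
\end{enumerate} \end{thm}

No assertion is made about ends which face compressible components of $\bd C$.

The general plan of the proof comes from \cite{Ag} and \cite{CG}. One uses an end
reduction to find a surface in an auxiliary covering space, pulls it tight around a
system of geodesics, projects it to $M$, and replaces it by an embedded surface. Following
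Soma \cite{So} we do the tightening in a branched covering space. In pinched negative
curvature the tight surface has bounded area, and this is what keeps it away from a given
compact set. In nonpositive curvature it can be arbitrarily large, and it can run through
the compact set along large flat regions.

Two arguments take the place of the area bound. The first bounds the \textit{number} of
pieces in which the surface passes through the compact set, although it gives no bound on
their size. Each piece has a point near which the surface is definitely curved, because a
flat plane has quadratic growth while a surface group has exponential growth. The second
argument is topological. It uses the $\R^2$-irreducibility of $\R^3$, in the manner of
\cite{My}, to remove a bounded number of pieces. The geodesics we use form a graph, so we
need neither closed geodesics nor a Margulis lemma. The tameness theorems quoted above are
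not used.

Section 2 derives Theorems 1 and 3 from Theorem 2, whose proof occupies sections 3--8.
Section 3 constructs the geodesic graphs, and section 4 contains the 3-manifold topology.
Sections 5 and 6 construct the branched covering spaces and the tight surfaces. Section 7
gives the growth argument. The pieces are assembled in section 8.

\section{The proofs of Theorems 1 and 3}

We write $\Mt$ for the universal covering space of $M$ and $Q$ for the group of covering
translations. If $M$ is nonpositively curved, then $\Mt$ is homeomorphic to $\R^3$, so $M$
is aspherical and $\mathbf{P}^2$-irreducible. We begin with some degenerate cases; for
the cyclic case compare \cite[Example 2.7]{Be}.

\begin{lem} Let $M$ be a connected, nonpositively curved, open 3-manifold for which $Q$ is
trivial, infinite cyclic, or the group of a closed, orientable surface $F$. Then either
$M$ is tame, or $F$ has genus at least two and there is a minimal non-empty, closed,
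convex, $Q$-invariant set $\CC\subseteq\Mt$ which has non-empty interior. \end{lem}

\begin{proof} Suppose there is no minimal set. By Zorn's lemma there are non-empty,
closed, convex, invariant sets $\CC_n$ whose distances from a point $o$ tend to infinity. A
subsequence of the functions $d(\cdot,\CC_n)-d(o,\CC_n)$ converges to a $Q$-invariant,
convex, 1-Lipschitz function $b$. Through each point there is a geodesic line along which
$b$ has slope one, so $b$ is a Busemann function \cite[Lemma 3.4]{BGS}. Its gradient flow
expresses $M$ as the product of $\R$ and a surface with finitely generated fundamental
group. Hence $M$ is tame.

Now let $\CC$ be a minimal set. If $Q$ is abelian, then the displacement function of each
element is convex and $Q$-invariant, and so is constant on $\CC$. The flat torus theorem
\cite[II.7.1]{BH} then gives an invariant flat on which $Q$ acts cocompactly. If $Q$ is not
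abelian and $\CC$ has empty interior, then the relative interior of $\CC$ is a contractible,
totally geodesic submanifold of dimension at most two \cite[Theorem 1.6]{ChG}, and its
quotient must be a closed surface. In both cases $M$ is the normal bundle of a compact
submanifold, so is tame. \end{proof}

\begin{proof}[Proof of Theorem 3 (1)] Let $U$ be the component in question. Every loop in
$M$ is homotopic into $C$, so $U\cap C=S$. The surface $S$ is $\pi_1$-injective in $M$, so
$\pi_1(M)$ is the free product of $\pi_1(U)$ and $\pi_1(M-\inte U)$ amalgamated along
$\pi_1(S)$. The second factor is the whole group, hence $\pi_1(U)=\pi_1(S)$. Thus $U$ lifts
homeomorphically to the covering space corresponding to $\pi_1(S)$, which is $S\times\R$ by
Theorem 2. There $S$ is isotopic to a level surface \cite{Wa}, and $U$ is one of its
sides. \end{proof}

\begin{proof}[Proof of Theorem 1] By Tucker's theorem \cite{Tu} $M$ is tame if and only if
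each component of the complement of each compact polyhedron has finitely generated
fundamental group. This property descends from a finite covering space. A subgroup of
finite index in a finitely generated, torsion-free, indecomposable group is indecomposable
by Stallings' theorem on ends. So we may assume that $M$ is orientable. By Lemma 2.1 we may
assume that $\pi_1(M)$ is neither trivial nor cyclic. Choose a core with no spheres in its
boundary. Its boundary is then incompressible, and Theorem 3 (1) applies to every
component. \end{proof}

\begin{proof}[Proof of Theorem 3 (2)] Necessity is Theorem 1. Sufficiency is a known
consequence of the work of Thurston and Leeb; a proof is given in \cite[section 2]{Be}.
\end{proof}

\section{Balanced geodesic graphs}

A tame manifold as in Theorem 2 is homeomorphic to $F\times\R$ by \cite[Theorem 10.6]{He}.
So for the rest of the paper we assume that $M$ is orientable, that $Q=\pi_1(F)$ with $F$ of
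genus $g\geq2$, and that $\CC$ is as in Lemma 2.1. Let $O=(\inte\CC)/Q$. The full pre-image
in $\Mt$ of a subset $A$ of $M$ is denoted by $\At$.

\begin{lem} Every compact subset $A$ of $M$ is carried into $O$ by some homeomorphism which
is isotopic to the identity. \end{lem}

\begin{proof} Let $A'$ be the image of $A$ under the nearest point projection onto $\CC/Q$.
By sliding along the geodesics normal to $\CC$ we can move $A$ into any given neighborhood
of $A'$. So it is enough to move $A'$ into the open set $O$. Near a point of $A'-O$ take the
vector field pointing towards a nearby point of $O$, and cut it off. By convexity its flow
carries $\CC/Q$ and $O$ into themselves, and every point of $\CC/Q$ which it moves goes into
$O$. A composition of finitely many such flows moves $A'$ into $O$. \end{proof}

Let $\Gamma$ be a finite graph in $M$ such that $\Gt$ is connected and is the union of the
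translates of finitely many geodesic segments. These translates are called \textbf{bars}.
We say that $\Gamma$ is \textbf{balanced} if there are a point $x_0$ and a $Q$-invariant
assignment of non-negative integers, called \textbf{ranks}, to the endpoints of the bars
with the following properties.
\begin{enumerate}
\item[(B1)] The endpoints of rank zero are the points of $Qx_0$. The directions of the bars
issuing from $x_0$ do not lie in a closed hemisphere.
\item[(B2)] Each endpoint of positive rank lies in the interior of a bar whose endpoints
have smaller rank.
\end{enumerate}
In particular, at no point of $\Gamma$ do the directions of $\Gamma$ lie in an open
hemisphere.

\begin{lem} Every finite union of geodesic segments in $O$ whose pre-image in $\Mt$ is
connected lies in a balanced graph. \end{lem}

\begin{proof} Let $x_0$ be a lift of one of the endpoints. Add four short segments at $x_0$
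whose directions do not lie in a closed hemisphere. Let $J_0=Qx_0$, and let $J_{i+1}$ be
the union of all the geodesic segments with endpoints in $J_i$. The union of the $J_i$ is
convex and invariant, so by minimality it is dense in $\CC$. A dense convex subset of $\CC$
contains $\inte\CC$; this follows from \cite[Theorem 1.6]{ChG}. Define the rank of a point
of $\inte\CC$ to be the least $i$ for which it lies in $J_i$. A point of rank $i>0$ is
interior to a segment with endpoints in $J_{i-1}$. Add such a segment for each orbit of
endpoints of positive rank, and repeat with the new endpoints. The ranks decrease, so this
process stops. \end{proof}

A \textbf{flat} is an isometrically embedded Euclidean plane in $\Mt$. It is totally
geodesic and divides $\Mt$ into two convex pieces.

\begin{lem} Let $\Gamma$ be balanced, and let $E$ be a flat containing a point $x$ of $\Gt$.
There is a unit speed path $\gamma:\R\rightarrow\Gt$ such that $\gamma(0)$ lies in the
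component of $E\cap\Gt$ containing $x$, the two halves of $\gamma$ otherwise lie on opposite
sides of $E$, and $d(\gamma(t),E)\geq c|t|$ for some $c>0$ and all large $|t|$. \end{lem}

\begin{proof} If $x\notin Qx_0$, then $x$ is interior to a bar, which we choose by (B2) if
$x$ is an endpoint. This bar is either transverse to $E$ or contained in $E$. In the second
case replace $x$ by one of its endpoints and repeat. After finitely many steps we reach a
transverse crossing or a point of $Qx_0$. In either case $\Gt$ leaves $E$ at this point
towards both sides, and we call the point $\gamma(0)$.

On each side follow the bar to its endpoint. At an endpoint of positive rank continue along
the bar given by (B2), in a direction in which the distance to $E$ does not decrease
initially. This distance is convex, so it does not decrease anywhere along the bar. After a
bounded number of steps we reach $Qx_0$. By (B1) some bar there makes an angle with the
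gradient of the distance which is acute and bounded away from $\pi/2$. By convexity,
following it increases the distance by a definite amount. Now repeat. \end{proof}

\section{End reductions and proper planes}

Fix a balanced graph $\Gamma$ and a regular neighborhood $J$ of it. Let $N=M-\Gamma$ and
$G=\pi_1(N)$, with base point on $\bd J$. Since $\Gamma$ does not lie in a 3-ball, $N$ is
irreducible and $G$ is torsion-free.

\begin{lem} There are an exhaustion $\{C_m\}$ of $M$ and compact, connected 3-manifolds
$R_m$ with $J\subseteq\inte R_1$ and $R_m\subseteq\inte R_{m+1}$ such that
\begin{enumerate}
\item $R_m$ is a component of a manifold obtained from $C_m$ by cutting 1-handles which
miss $J$,
\item $\bd R_m$ is incompressible in $M-J$, and $M-R_m$ has no compact component,
\item $V=\bigcup R_m$ is $\pi_1$-injective in $M$, and its universal covering space is
homeomorphic to $\R^3$.
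\end{enumerate} \end{lem}

\begin{proof} $V$ is an end reduction of $M$ at $J$ in the sense of Brin and Thickstun
\cite{BT}. For (1) and (2) see section 2 of \cite{My2}, in particular Lemma 2.2. For (3) see
Theorems 3.1 and 6.1 of that paper. \end{proof}

Since $\Gamma\subseteq V$ we have $\pi_1(V)=Q$. By (2) the group $G_m=\pi_1(R_m-\Gamma)$ is a
subgroup of $G$. Let $\Sigma_m=\bd R_m$, and for $i<k$ let $V_{i,k}=R_k-\inte R_i$. This is a
compact, irreducible 3-manifold with incompressible boundary.

\begin{lem} Every proper plane $\Pi$ in $V$ bounds a halfspace $\R^2\times[0,\infty)$.
\end{lem}

\begin{proof} This is the argument of \cite[Lemma 2.1]{My}. The group $Q$ is indecomposable
and not cyclic, so $\Pi$ separates $V$, and the closure $U$ of one side is simply connected.
Let $U_1$ and $U_2$ be disjoint lifts of $U$ to $\R^3$. A proper plane in $\R^3$ bounds a
halfspace on at least one side \cite{HM}. If $U_1$ is not a halfspace, then $U_2$ lies in the
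halfspace on the other side of $\bd U_1$. A halfspace is $\R^2$-irreducible \cite{My3}, so
$U_2$ is then a halfspace. \end{proof}

\begin{lem} For each $j$ there is a $k>j$ with the following property. If a loop in
$R_j-\Gamma$ is null-homotopic in $M$ and is homotopic in $N$ to a loop missing $\inte R_k$,
then it is null-homotopic in $N$. \end{lem}

\begin{proof} Suppose this fails for $j$. For $j\leq i<k$ let $\LL_{i,k}$ be the set of
non-trivial free homotopy classes of loops in $\Sigma_i$ which are null-homotopic in $M$ and
are homotopic in $V_{i,k}$ into $\Sigma_k$.

Whenever a singular annulus in $N$ has non-trivial core we can make it transverse to
finitely many of the $\Sigma_i$ and then, by incompressibility, remove the inessential
circles of intersection. Doing so for the annuli given by our assumption, and passing to
subannuli, shows that each $\LL_{i,k}$ is non-empty. In the same way
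$\LL_{i,k+1}\subseteq\LL_{i,k}$.

By the enclosing property of the characteristic submanifold \cite{JS,Jo} there is a compact,
incompressible subsurface $\Phi_{i,k}$ of $\Sigma_i$ such that a non-trivial loop in
$\Sigma_i$ is homotopic in $V_{i,k}$ into $\Sigma_k$ if and only if it is homotopic in
$\Sigma_i$ into $\Phi_{i,k}$. The sets of loops carried by incompressible subsurfaces of a
closed surface satisfy the descending chain condition. Hence for all large $k$ the set
$\LL_{i,k}$ is equal to a fixed non-empty set $\LL_i$.

Let $c_i\in\LL_i$. Choose $k$ with $\LL_{i+1,k}=\LL_{i+1}$ and an annulus in $V_{i,k}$ from
$c_i$ to $\Sigma_k$. Its last essential circle on $\Sigma_{i+1}$ is an element $c_{i+1}$ of
$\LL_{i+1}$ which is homotopic to $c_i$ in $V-\inte R_i$. Start with some $c_j$, join these
homotopies together, and cap off $c_j$ with a singular disk in $V$. This gives a proper map
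of $\R^2$ into $V$ under which large circles are essential in $V-J$. By the plane theorem
\cite{BBF,BF} there is a proper embedded plane in $V$ whose large circles are essential in
the complement of some compact set. Such a plane cannot bound a halfspace, which contradicts
Lemma 4.2. \end{proof}

\begin{lem} For all $j\geq1$ and $n\geq0$ there is a $k=k(j,n)>j$ with the following property.
Let $u$ be a map of a disk $\Delta$ into $M$ such that $u(\bd\Delta)$ misses $\inte R_k$.
Suppose $u^{-1}(\Gamma)$ lies in the interior of the union of at most $n$ disjoint subdisks
of $\inte\Delta$ whose boundaries are mapped into $R_j$. Then $u(\bd\Delta)$ is
null-homotopic in $N$. \end{lem}

\begin{proof} The case $n=0$ is trivial. Let $k'=k(j,n-1)$, and let $k$ be given by Lemma 4.3
for $k'$. Make $u$ transverse to $\Sigma_{k'}$ outside the subdisks. The outermost of the
resulting circles bound disjoint disks $\Delta_1,\ldots,\Delta_s$ which together contain all
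the subdisks. If each $\Delta_i$ contains fewer than $n$ of them, then by induction each
$u(\bd\Delta_i)$ is null-homotopic in $N$, and so is $u(\bd\Delta)$. Otherwise one of them,
say $\Delta_1$, contains all of them. Then $u(\bd\Delta)$ is homotopic in $N$ to
$u(\bd\Delta_1)$, and Lemma 4.3 applies. \end{proof}

The $G_m$ need not exhaust $G$. The next lemma is a substitute for this. Its proof is modeled
on Scott's proof of coherence \cite{Sc2}.

\begin{lem} Let $H_0$ be a finitely generated subgroup of $G$. For all large $m$ there is a
free subgroup $T$ of $G$ such that $G_m$ and $T$ generate their free product $G_m*T$ and this
group contains $H_0$. \end{lem}

\begin{proof} $G$ is the direct limit of the groups $G_m'=\pi_1(C_m-\Gamma)$. By Lemma 4.1 (1),
$G_m'$ is the free product of $G_m$, a free group, and the groups $\pi_1(D)$ of the other
pieces $D$ into which $C_m$ is cut.

We first show that a non-trivial, finitely generated, indecomposable, non-cyclic subgroup
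$T_1$ of $G$ is conjugate into some $G_m$. It is finitely presented \cite{Sc2}, so it lifts to
$G_m'$ for large $m$. Fix $t\neq1$ in $T_1$, and increase $m$ until $t$ is homotopic in $C_m$
into $\Gamma$. By the Kurosh theorem $T_1$ is conjugate into $G_m$ or into some $\pi_1(D)$. In
the second case $t$ is conjugate in $\pi_1(C_m)$ into both of the free factors $\pi_1(D)$ and
$\pi_1(R_m)$. It is then trivial in $\pi_1(D)$, hence in $G$, a contradiction.

Let $r$ be the least number such that $H_0\subseteq\langle G_m,T\rangle$ for some $m$ and some
$r$-generator subgroup $T$ of $G$. Every such $T$ is free of rank $r$. Otherwise its Grushko
decomposition would have a factor $T_1$ as above. After increasing $m$ we could replace the
two or more generators of $T_1$ by a single conjugating element.

Fix such a $T$, and suppose $G_m*T\rightarrow G$ is not injective. Then for some $m'\geq m$
there is a lift $G_{m'}*T\rightarrow G_{m'}'$ which is not injective. By the Kurosh theorem
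its image has the form $G_{m'}*T'$, and $T'$ is a quotient of $T$. Together with $G_{m'}$ the
image of $T'$ in $G$ generates a group containing $H_0$, so that image is free of rank $r$.
Hence $T'$ is free of rank $r$, and $G_{m'}*T$ is not Hopfian. This is impossible because it
is finitely generated and residually finite \cite{He2}. \end{proof}

A \textbf{level} is an embedded closed surface in $M$ whose inclusion induces an isomorphism
of fundamental groups. Each level separates the two ends of $M$. We call one end the upper
one, so that it makes sense to be \textbf{above} or \textbf{below} a level. A core of $V$
without spheres in its boundary is a product \cite[Theorem 10.6]{He}, so $V$ contains a level
$F_0$. After a finger move we may assume that some point $z$ of $\Gamma$ is below $F_0$. After
discarding some of the $R_m$ we may assume that $F_0\subseteq\inte R_1$. Let $R_m^+$ be the
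closure of the part of $R_m$ above $F_0$.

\begin{lem} Let $Q_0=\pi_1(F_0)$. \begin{enumerate}
\item $Q_0\cap aQ_0a^{-1}=1$ for every $a\in\pi_1(R_m)-Q_0$.
\item The covering space of $R_m^+$ corresponding to $Q_0$ is $F_0\times[0,1]$ minus a closed
subset of $F_0\times\{1\}$.
\end{enumerate} \end{lem}

\begin{proof} Suppose (1) fails. Then some non-trivial element fixes two adjacent edges of the
tree dual to $F_0$. So on one side of $F_0$, say in $R_m^+$, there is an essential singular
annulus with both ends on $F_0$. By the annulus theorem \cite{Ja} there is an embedded one.
The part of $M$ above $F_0$ is homotopy equivalent to $F_0$, so there the annulus is parallel
into $F_0$ \cite[Proposition 5.4]{Wa}. The region of parallelism lies in $R_m$ because $M-R_m$
has no compact component. This contradicts the fact that the annulus is essential.

By Simon's theorem on peripheral subgroups \cite{Si} the covering space in (2) is a compact
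manifold minus a closed subset of its boundary. That manifold is irreducible and $F_0$ carries
its fundamental group, so it is a product \cite[Theorem 10.2]{He}. \end{proof}

\section{Branched covering spaces}

A \textbf{standard ball} is a small open metric ball $B$ in $M$ which is centered on $\Gamma$
and meets $\Gamma$ in a union of radii. Let $\widehat{B}$ be obtained from the universal
covering space of $B-\Gamma$ by adding limits for those Cauchy sequences whose images
converge in $B$.

\begin{lem} $\widehat{B}$ is locally CAT(0). \end{lem}

\begin{proof} Lift $B$ to $\Mt$. Extend the radii to rays, and extend the rays to complete
geodesics. The universal covering space of the complement of the rays restricts to a covering
space of the complement of the complete geodesics. The two have the same completion, and
$\widehat{B}$ is a ball in it. By a theorem of Allcock \cite[Theorem 1.2]{Al} such a completion
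is locally CAT(0) provided that its tangent cones are CAT(0). Each tangent cone is either
$\R^3$ or the cone on the completion $\Sigma$ of the universal covering space of $S^2-P$, where
$P$ is a finite set which lies in no open hemisphere. It suffices to show that $\Sigma$ is
CAT(1) \cite[II.3.14]{BH}.

$\Sigma$ is a spherical complex with finitely many shapes, and its links are lines or circles
of length $2\pi$. By \cite[II.5.4]{BH} we need only exclude a closed geodesic of length less
than $2\pi$. Its image in $S^2$ would lie in an open hemisphere $U$. Some point of $P$ lies
outside $U$, so $U-P$ is $\pi_1$-injective in $S^2-P$. The geodesic therefore lies in the
completed universal covering space of $U-P$. Central projection takes it to a closed local
geodesic in the completed universal covering space of a punctured Euclidean plane. That space
is CAT(0), a contradiction. \end{proof}

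A \textbf{partial filling} is a connected Riemannian 3-manifold $Z$ with a local isometry
$q:Z\rightarrow M$ such that $q^{-1}(N)$ is a covering space of $N$ and, for each standard ball
$B$, each component of $q^{-1}(B)$ is either a copy of $B$ or a covering space of $B-\Gamma$.

\begin{lem} Let $Z$ be a partial filling. Then $Z$ is aspherical, and $\pi_1(Z)$ acts
isometrically on a complete CAT(0) space $X$ which contains the universal covering space $\Zt$
as an invariant open subset. Each point of $X-\Zt$ has arbitrarily small neighborhoods whose
intersections with $\Zt$ are contractible. \end{lem}

\begin{proof} Take as charts $Z$ itself and one copy of $\widehat{B}$ for each component of the
second kind. The regular part of that copy covers the component, so maps to $Z$. Consider the
groupoid of germs of local isometries between charts which commute with these maps to $Z$. A
germ is determined by its restriction to the regular part, and between copies of $\widehat{B}$
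it is locally a covering translation. Thus the groupoid is Hausdorff. It is complete, since
its orbit space is the metric completion of $Z$. By Lemma 5.1 it has curvature at most zero.

By the developability theorem \cite[III.$\mathcal{G}$.2.15]{BH} it is equivalent to the action
of a group on a complete CAT(0) space $X$ which is locally isometric to the charts. The regular
part of $X$ is a regular covering space of $Z$. The universal covering space of $B-\Gamma$ is
contractible, so the other points of $X$ have neighborhoods of the stated kind. Hence maps of
polyhedra into $X$ can be pushed off these points by arbitrarily small homotopies. It follows
that the regular part is contractible, and so is $\Zt$. \end{proof}

\section{Surfaces of nearly least area}

In this section $\pi_1(F)$ acts isometrically on a complete CAT(0) space $X$. A
\textbf{spanning pair} $(d,f)$ consists of a piecewise Euclidean metric $d$ on $F$ and an
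equivariant 1-Lipschitz map $f:(\Ft,d)\rightarrow X$, where $\Ft$ is the universal covering
space of $F$. Let $\Amin$ be the infimum of $\area(d)$ over all spanning pairs. We call the
pair \textbf{tight} if every cone angle of $d$ is at least $2\pi$.

A surface of least area need not exist, so we work with approximations. The idea that
minimizing surfaces in a CAT(0) space inherit nonpositive curvature is well known; compare
Petrunin and Stadler \cite{PS}.

Let $\tau$ be a triangulation, not necessarily simplicial, of a piecewise Euclidean surface
$(F,d)$ by Euclidean triangles. Give an edge $e$ the weight
$w_e=(\cot\alpha+\cot\beta)/4$, where $\alpha$ and $\beta$ are the angles opposite $e$. If $u$
is an equivariant map from the vertices in $\Ft$ to a metric space, let $\ell_e(u)$ be the
distance between the images of the ends of $e$, and let
\[ \mathcal{E}(u)=\sum_e w_e\,\ell_e(u)^2. \]

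\begin{lem} We have $\area(d)=\sum w_e|e|^2$. The sum of the areas of the Euclidean triangles
with sides $\ell_e(u)$ is at most $\mathcal{E}(u)$. If $u$ maps into $X$, then
$\Amin\leq\mathcal{E}(u)$. \end{lem}

\begin{proof} Consider an affine map from a triangle with angles $\alpha_i$ onto a triangle
whose corresponding opposite sides have lengths $\ell_i$. The integral of half the squared norm
of its derivative is $\frac14\sum\ell_i^2\cot\alpha_i$. This is at least the area of the image,
with equality for an isometry. The first two assertions follow.

By Reshetnyak's theorem \cite{Re} a geodesic triangle in $X$ is filled by a 1-Lipschitz map of
its comparison triangle which preserves length along the sides. Let $m_e$ be the side lengths
of any non-degenerate Euclidean triangles on $\tau$. The triangles with sides
$(\ell_e(u)^2+\ep^2m_e^2)^{1/2}$ are non-degenerate, and their affine maps onto the comparison
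triangles are 1-Lipschitz, because the corresponding quadratic forms add. Thus they form a
spanning pair. Its area is at most $\mathcal{E}(u)+\ep^2\sum w_em_e^2$. Let $\ep$ tend to zero.
\end{proof}

\begin{lem} There are tight spanning pairs with area arbitrarily close to $\Amin$. \end{lem}

\begin{proof} Start with a spanning pair $(d,f)$ whose area is close to $\Amin$. By \cite{BZ}
the metric $d$ has a simplicial triangulation $\tau$ by acute triangles, so that all $w_e>0$.
Then $\mathcal{E}(f)\leq\area(d)$.

Fix a hyperbolic structure on $F$. Colin de Verdi\`ere \cite{CV} showed that the equivariant
map $y$ of the vertices into $\HH$ which minimizes $\mathcal{E}$ spans a geodesic triangulation
with non-degenerate triangles. Let $m_e=\ell_e(y)$. For $\lambda>0$ let $u_\lambda$ be the
equivariant map of the vertices into $X$ which minimizes
\[ \mathcal{E}(u)+\lambda\sum_v d_X(u(v),f(v))^2, \]
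where $v$ runs over one vertex from each orbit. It exists because this function is continuous
and uniformly convex. The minimum value is at most $\area(d)$.

Fix a small $\ep>0$, and regard $(u_\lambda,y)$ as a map into the CAT(0) space $X\times\ep\HH$.
Its edge lengths are $(\ell_e(u_\lambda)^2+\ep^2m_e^2)^{1/2}$. As in Lemma 6.1 they define a
spanning pair $(d_\lambda,f_\lambda)$ of area at most $\area(d)+\ep^2\sum w_em_e^2$. The edge
lengths are bounded and the triangles are uniformly non-degenerate. So along a sequence
$\lambda\rightarrow0$ the metrics $d_\lambda$ converge to a piecewise Euclidean metric $d^*$.

Suppose the cone angle of $d^*$ at $v$ is less than $2\pi$. Then there is a $\theta>0$ such
that for small $\lambda$ the angles in $X\times\ep\HH$ between successive edges at $v$ have sum
at most $2\pi-4\theta$, since they do not exceed the comparison angles. The completed space of
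directions is CAT(1) \cite[II.3.19]{BH}, and in such a space a closed curve of length
$\ell<2\pi$ lies in a ball of radius $\ell/4$. So there is a direction which makes an angle of
at most $(\pi-\theta)/2$ with every edge at $v$. Move the orbit of $v$ in this direction. By
the first variation formula $\mathcal{E}$ decreases at a rate bounded below independently of
$\lambda$. The second term increases at a rate of at most $2(\lambda\area(d))^{1/2}$. For small
$\lambda$ this contradicts the minimizing properties of $u_\lambda$ and $y$.

Thus all the cone angles of $d^*$ are at least $2\pi$. For small $\lambda$ the map $f_\lambda$
is 1-Lipschitz for the metric $(1+\ep)d^*$, and this is the required pair. \end{proof}

Let $D_r$ be the Euclidean disk of radius $r$ about the origin. A map is an
\textbf{$\eta$-isometry} if it changes each distance by at most $\eta$. The next lemma is the
reason for making the area nearly minimal. It says that an intrinsically flat part of the
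surface is neither folded nor collapsed by $f$.

\begin{lem} Given $r,\eta>0$ there is a $\delta>0$, independent of $X$, with the following
property. Let $(d,f)$ be a tight spanning pair with $\area(d)\leq\Amin+\delta$. Suppose that
the ball of radius $L=11r$ about $p\in\Ft$ embeds in $F$ and has total curvature at least
$-\delta$. Then there is a map $\varphi:D_r\rightarrow B(p,L)$ such that $\varphi(0)=p$ and
$f\circ\varphi$ is an $\eta$-isometry. \end{lem}

\begin{proof} By the Gauss--Bonnet formula the angles of a geodesic triangle in $B(p,L)$ are
within $\delta$ of its comparison angles. The logarithm at $p$ is 1-Lipschitz and maps $B(p,L)$
onto a ball in a Euclidean cone of angle between $2\pi$ and $2\pi+\delta$. As $\delta$ tends to
zero its distortion of distances therefore tends to zero. Choose a nearly equilateral geodesic
triangle $\Delta$ with vertices at distance $10r$ from $p$. For small $\delta$ it surrounds $p$,
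its sides are at distance at least $4r$ from $p$, and its comparison triangle $\bar\Delta$ has
area at most $\area(\Delta)+\delta'$, where $\delta'$ tends to zero with $\delta$.

Let $\varphi:\bar\Delta\rightarrow B(p,L)$ be a 1-Lipschitz filling of $\Delta$. Its image
contains $p$, and we take a pre-image of $p$ as the origin. Then $D_{4r}\subseteq\bar\Delta$.
Cut $F$ along the sides of $\Delta$, discard the inside, and glue in $\bar\Delta$. Using
$f\circ\varphi$ on $\bar\Delta$ we get a spanning pair $(d',f')$ with
$\area(d')\leq\Amin+\delta+\delta'$.

Let $x$ and $y$ be distinct points of $D_r$. Construct the two equilateral triangles on the
segment $xy$. Their circumscribed disks lie in the interior of $D_{4r}$, and neither contains
the fourth vertex. Take a Delaunay triangulation of $(F,d')$ whose vertices are these four
points and the cone points. It contains the two triangles, and all its weights are
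non-negative \cite{BS}. The weight of $xy$ is $1/(2\sqrt3)$. Since $f'$ is 1-Lipschitz, Lemma
6.1 gives
\[ \Amin\leq\mathcal{E}(f')\leq\area(d')-\frac{|x-y|^2-d_X(f'(x),f'(y))^2}{2\sqrt3}. \]
Hence $f'|D_r$ is an $\eta$-isometry as soon as $2\sqrt3(\delta+\delta')\leq\eta^2$. \end{proof}

\section{Flats which meet the graph}

The kernel of $\pi_1(\Gamma)\rightarrow Q$ is normally generated by finitely many elements, and
$\pi_1(V)=Q$. So we can fix $j$ such that every loop in $\Gt$ is null-homotopic in
$\inte\Rt_j$.

\begin{lem} There are $r\geq1$ and $\eta>0$ with the following property. Let $u:U\rightarrow\Mt$
be a map of a metric space, and let $P$ be a compact component of $u^{-1}(\Rt_j)$ which meets
$u^{-1}(\Gt)$. Then there is a point $p\in P\cap u^{-1}(\Gt)$ for which there is no map
$\varphi:D_r\rightarrow U$ such that $\varphi(0)=p$ and $u\circ\varphi$ is an $\eta$-isometry.
\end{lem}

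\begin{proof} Fix a continuous equivariant map $h:\Gt\rightarrow\HH$. It is a quasi-isometry
for the path metric on $\Gt$. The set $h(u(P)\cap\Gt)$ is compact. Choose $p$ so that
$h(u(p))$ is a point of this set which is farthest from some point of $\HH$. Then the set lies
in a closed horoball whose boundary passes through $h(u(p))$. We show that this choice of $p$
works.

Otherwise there are examples $(u_n,P_n,p_n,\varphi_n)$ with $r_n\rightarrow\infty$ and
$\eta_n\rightarrow0$. Translate by elements of $Q$ and pass to a subsequence. Then $u_n(p_n)$
converges to a point $x$ of $\Gt$, the maps $u_n\circ\varphi_n$ converge uniformly on compact
sets to an isometry onto a flat $E$ through $x$, and the horoballs converge to a horoball $\Hb$
with $h(x)\in\bd\Hb$. We use the limit map to identify $E$ with $\R^2$.

Let $T$ be the component of $E\cap\inte\Rt_j$ which contains $x$. It is a surface without
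boundary which is closed in $\inte\Rt_j$. A path in $\Gt$ with endpoints off $E$ has a mod 2
intersection number with $T$. By the choice of $j$ this number depends only on the endpoints.
If it is odd we say that the endpoints are \textbf{separated}.

We claim that if a path $\beta$ in $\Gt$ has separated endpoints, then $h(\beta)$ meets $\Hb$.
Choose a compact, connected subsurface $T_0$ of $T$ whose interior contains $x$ and
$\beta\cap T$. For large $n$ the map $u_n\circ\varphi_n|T_0$ is close to the inclusion. Its
image therefore lies in $\Rt_j$, so $\varphi_n(T_0)\subseteq P_n$. It also has odd intersection
number with $\beta$. Thus $\beta$ meets $u_n(P_n)$, so $h(\beta)$ meets the $n^{th}$ horoball.
The claim follows on passing to the limit.

By (B1) and (B2) there is a constant $a_0$ such that every point of $\HH$ is within $a_0$ of
$h(\Gt-E)$. There is also a constant $a$ with the following property. Given a path in $\HH$ and
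two points of $\Gt$ whose images are within $a_0$ of its ends, the two points can be joined by a
path in $\Gt$ whose image stays within $a$ of the given path. Call this a \textbf{shadow} of the
given path. Let $\Omega$ be the set of points of $\Gt-E$ whose images are at distance more than
$a$ from $\Hb$. The complement of a horoball is path connected. So by the claim no two points of
$\Omega$ are separated.

Let $\gamma$ be the path given by Lemma 3.3, and let $t$ be large. Below, the $c_i$ are positive
constants which do not depend on $t$. The path $\gamma$ crosses $E$ just once, at a point of $T$,
so $\gamma(t)$ and $\gamma(-t)$ are separated. Hence one of them, say $y$, is separated from
every point of $\Omega$. We have $d(h(y),h(x))\leq c_1t$. Since $d(y,E)\geq ct$, every point of
$h(T\cap\Gt)$ is at distance at least $c_2t$ from $h(y)$.

Consider the geodesic rays from $h(y)$ which make an angle of at most $\pi/4$ with the direction
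pointing away from the center of $\Hb$. Along each of them the Busemann function of $\Hb$
increases at a rate of at least $1/\sqrt2$. So each has an initial segment of length at most
$c_3t$ which ends at distance more than $a+a_0$ from $\Hb$. A shadow of this segment joins $y$ to
a point of $\Omega$, and therefore meets $T$. Take $\lfloor e^{c_2t/2}\rfloor$ equally spaced
rays, and for each choose such a point of $T$.

The images of these points in $\HH$ lie within $a$ of their rays and at distance at least $c_2t$
from $h(y)$. Their mutual distances therefore tend to infinity with $t$. Since $Q$ acts properly
on $\Mt$ and cocompactly on $\Gt$, the points themselves are at mutual distance at least one when
$t$ is large. But they all lie in the Euclidean plane $E$, within $c_4t$ of $x$, where there is
room for at most $c_5t^2$ such points. This is a contradiction. \end{proof}

\section{The surface group case}

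\begin{lem} Every balanced graph $\Gamma$ lies below some level. \end{lem}

\begin{proof} We keep the notation of sections 4 and 7.

\textit{The constants.} Take $r$ and $\eta$ from Lemma 7.1, and then $\delta$ and $L$ from Lemma
6.3. Let
\[ \rho=\min\{1,d(\Gamma,\bd R_j)\},\qquad \omega=4\pi(g-1),\qquad
b=\frac{(\pi+\omega/2)(3L)^2}{\pi\rho^2}. \]
Let $n$ be an integer with $n\geq b\omega/\delta$, and let $k=k(j+1,n)$ be given by Lemma 4.4.
Choose compact, connected 3-manifolds $A_1$, $A_2$, $A_3$ in $M$, each in the interior of the
next. We require that $\inte A_1$ contain $R_k$ and the closed $3L$-neighborhood of $\Gamma$,
and that for $i=1,2$ the kernel of $\pi_1(A_i)\rightarrow Q$ die in $\pi_1(A_{i+1})$.

\textit{The covering space.} By Lemma 4.5 the image of $\pi_1(A_3-\Gamma)$ in $G$ lies in a
subgroup $G_m*T$ with $m\geq k$. Both $R_m-\Gamma$ and $A_3-\Gamma$ lift homeomorphically to the
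corresponding covering space of $N$, and the lifts agree on $R_k-\Gamma$. Put $\Gamma$ back into
this lift. The result is a 3-manifold $W$ which contains copies of $R_m$ and $A_3$ and has a local
isometry to $M$. By van Kampen's theorem $\pi_1(W)=\pi_1(R_m)*T$.

The image of $\pi_1(A_2)$ in $\pi_1(W)$ is $Q_0=\pi_1(F_0)$, by the choice of $A_3$. By Lemma 4.6
(1), $Q_0$ meets its conjugate by any element of $\pi_1(W)-Q_0$ trivially. Let $Z'$ be the
covering space of $W$ corresponding to $Q_0$, and let $q:Z'\rightarrow M$ be the induced local
isometry. One component of the pre-image of $A_2\subseteq W$ in $Z'$ is a copy of $A_2$. Denote
the copies of $\Gamma$, $z$, and $F_0$ in it by $\Gamma_0$, $z_0$, and $F_0$. Each of the other
components is the covering space of $A_2$ corresponding to the kernel of
$\pi_1(A_2)\rightarrow Q$. We identify it with $\At_2\subseteq\Mt$, and call it and its subsets
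$\At_1$, $\Rt_j$, $\Gt$, etc. \textbf{remote}. Note that $q^{-1}(\Gamma)$ is the union of
$\Gamma_0$ and the remote copies of $\Gt$.

Let $Z=Z'-\Gamma_0$. It is a partial filling. By the choice of $A_2$,
\begin{equation}
\text{every loop in a remote $\At_1$ is null-homotopic in $Z$.} \tag{$*$}
\end{equation}

The component of the pre-image of $R_m^+$ which contains $F_0$ is described by Lemma 4.6 (2). It
misses $z_0$ and meets $\Gamma_0$ in a compact set. So for $s$ close to 1 the surface
$S=F_0\times\{s\}$ misses $\Gamma_0$, and the region between $F_0$ and $S$ misses $z_0$. Identify
$S$ with $F$. Its group injects into $\pi_1(Z')$, hence into $\pi_1(Z)$, and acts on the space $X$
of Lemma 5.2.

\textit{Counting the intersections.} By Lemma 6.2 there is a tight spanning pair $(d,f)$ for this
action with $\area(d)\leq\Amin+\delta$. It descends to a map $\bar f$ from $F$ to $X/\pi_1(Z)$, a
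space which contains $Z$. The total curvature of $d$ is $-\omega$.

Suppose $\bar f(p)$ lies in a remote $\Gt$. The ball $B(p,3L)$ is then mapped into the
corresponding $\At_1$. By ($*$) there is no essential loop at $p$ of length at most $6L$, so this
ball is an embedded disk. Moreover the ball of radius $3L$ about $\bar f(p)$ in $\Mt$ is convex,
so it lifts isometrically to $X$. Thus on $B(p,3L)$ it does not matter whether we measure
distances between image points in $X$ or in $\Mt$.

Let $P$ be a component of the pre-image of a remote $\Rt_j$ whose image meets the corresponding
$\Gt$. Apply Lemma 7.1 to the restriction of $\bar f$ to the pre-image of that remote $\At_1$,
and let $p_P$ be the resulting point. By Lemma 6.3 the ball $B(p_P,L)$ has total curvature less
than $-\delta$.

The balls $B(p_P,\rho)$ for different $P$ have disjoint interiors, and each has area at least
$\pi\rho^2$. By the Gauss--Bonnet formula $B(p_P,3L)$ has area at most $(\pi+\omega/2)(3L)^2$. It
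follows that no point of $F$ lies in more than $b$ of the balls $B(p_P,L)$. The curvature of $d$
is nowhere positive, so the number of components $P$, summed over all the remote copies, is at
most $b\omega/\delta\leq n$.

\textit{Removing the intersections.} The remote copies of $\At_1$ are at a positive distance from
the complement of $Z$. By the last assertion of Lemma 5.2 we can push $\bar f$ into $Z$ by a small
change, made simplex by simplex over a fine triangulation of $F$, which does not affect the
pre-images of these sets. The new map is homotopic in $Z$ to the inclusion of $S$, because $Z$ is
aspherical. Make a further small change, away from the pre-images of the remote $\Rt_j$, to get a
map $u:F\rightarrow Z$ which is transverse to the remote $\bd\Rt_{j+1}$ and $\bd\At_1$. Then
$(qu)^{-1}(\Gamma)$ lies in the interiors of at most $n$ components of the pre-images of the
remote $\Rt_{j+1}$.

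By ($*$) each component of the pre-image of a remote $\At_1$ is $\pi_1$-trivial in $F$. So it lies
in a disk bounded by one of its boundary curves. The outermost of these disks are disjoint and
contain $(qu)^{-1}(\Gamma)$. Let $\Delta$ be one of them. The loop $qu(\bd\Delta)$ lies in
$\bd A_1$, so misses $R_k$. Fill in the holes of those of the above $n$ components which lie in
$\Delta$, and keep the outermost of the resulting disks. These form a family of subdisks as in
Lemma 4.4. Hence $qu(\bd\Delta)$ is null-homotopic in $N$. Lift the null-homotopy to the covering
space $q^{-1}(N)$, and use it to redefine $u$ on $\Delta$. Doing this for each $\Delta$ gives a map
$u':F\rightarrow q^{-1}(N)$. Since $Z$ is aspherical, $u'$ is homotopic in $Z$ to the inclusion of
$S$.

\textit{Finding the level.} This homotopy and the region between $F_0$ and $S$ form a finite
3-chain in $Z'$ with boundary $u'(F)-F_0$. The chain misses $z_0$. Its local degree is constant
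along each remote $\Gt$, since that set is connected and misses the boundary of the chain. The
constant is zero because the set is closed and not compact. So the chain has degree zero at every
point of $q^{-1}(z)$. Projecting it to $M$ shows that the singular surface $qu'(F)$ in $N$ is
homologous to $F_0$ in $M-\{z\}$.

Gabai \cite[Corollary 6.18]{Ga} proved that the singular and embedded Thurston norms agree. So
$qu'(F)$ is homologous in $N$ to an embedded surface for which the sum of $-\chi$ over the
components of positive genus is at most $2g-2$. Since $M$ is homotopy equivalent to $F$, a
component which is not null-homologous in $M$ maps to $F$ with degree $\pm1$, and so has genus at
least $g$. There is therefore exactly one such component $F'$, it has genus $g$, and the other
components are spheres and tori. A degree one map between closed orientable surfaces of the same
genus is a homotopy equivalence, so $F'$ is a level.

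Each sphere bounds a ball. Each torus is compressible, so bounds a solid torus or lies in a ball.
The compact regions bounded by these components cannot contain $\Gamma$, which carries $Q$. Hence
$F'$ is homologous to $F_0$ in $M-\{z\}$, and so $z$ is below $F'$. Since $\Gamma$ is connected and
misses $F'$, all of $\Gamma$ is below $F'$. \end{proof}

\begin{proof}[Proof of Theorem 2] We first show that every compact subset $A$ of $M$ lies below
some level. By Lemma 3.1 we may assume that $A$ is a connected, triangulated, 3-dimensional
submanifold of $O$ which carries $Q$. After a small isotopy its 1-skeleton $A^{(1)}$ is a union of
geodesic segments. By Lemmas 3.2 and 8.1 there is a level $F'$ with $A^{(1)}$ below it.

Put $F'$ in general position. It meets the 2-simplices of $A$ in circles, each of which bounds a
disk in $F'$. Remove these circles by the usual isotopies across 3-balls, beginning with those
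which are innermost in the 2-simplices. The boundary of each such ball misses $A^{(1)}$, and the
ball cannot contain $A^{(1)}$, so the isotopies fix $A^{(1)}$. Then $F'$ misses the 2-skeleton of
$A$. It cannot lie in a 3-simplex, so $A$ is below it.

By symmetry every compact set also lies above some level. Thus there are disjoint levels $F_i$,
$i\in\mathbf{Z}$, each below the next, such that $M$ is the union of the compact regions between
successive ones. Each region is homeomorphic to $F\times[0,1]$ by \cite[Theorem 10.2]{He}.
Therefore $M$ is homeomorphic to $F\times\R$. \end{proof}

\begin{thebibliography}{99}

\bibitem{Ag}
I. Agol, {\it Tameness of hyperbolic 3-manifolds}, arXiv:math/0405568.

\bibitem{Al}
D. Allcock, {\it Completions, branched covers, Artin groups and singularity theory},
Duke Math. J. 162 (2013), 2645--2689.

\bibitem{BGS}
W. Ballmann, M. Gromov, and V. Schroeder, {\it Manifolds of nonpositive curvature},
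Progress in Math. 61, Birkh\"auser (1985).

\bibitem{Be}
I. Belegradek, {\it Topology of open nonpositively curved manifolds}, arXiv:1306.1256.

\bibitem{BS}
A. Bobenko and B. Springborn, {\it A discrete Laplace--Beltrami operator for simplicial
surfaces}, Discrete Comput. Geom. 38 (2007), 740--756.

\bibitem{Bo}
F. Bonahon, {\it Bouts des vari\'et\'es hyperboliques de dimension 3}, Ann. of Math. 124
(1986), 71--158.

\bibitem{Bow}
B. Bowditch, {\it Notes on tameness}, Enseign. Math. 56 (2010), 229--285.

\bibitem{BH}
M. Bridson and A. Haefliger, {\it Metric spaces of non-positive curvature}, Grundlehren
Math. Wiss. 319, Springer (1999).

\bibitem{BT}
M. Brin and T. Thickstun, {\it Open, irreducible 3-manifolds which are end 1-movable},
Topology 26 (1987), 211--233.

\bibitem{BBF}
E. M. Brown, M. S. Brown, and C. D. Feustel, {\it On properly embedding planes in
3-manifolds}, Proc. Amer. Math. Soc. 55 (1976), 461--464.

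\bibitem{BF}
E. M. Brown and C. D. Feustel, {\it On properly embedding planes in arbitrary 3-manifolds},
Proc. Amer. Math. Soc. 94 (1985), 173--178.

\bibitem{BZ}
Yu. Burago and V. Zalgaller, {\it Polyhedral embedding of a net}, Vestnik Leningrad. Univ.
15 (1960), 66--80.

\bibitem{CG}
D. Calegari and D. Gabai, {\it Shrinkwrapping and the taming of hyperbolic 3-manifolds},
J. Amer. Math. Soc. 19 (2006), 385--446.

\bibitem{Ca}
R. Canary, {\it Ends of hyperbolic 3-manifolds}, J. Amer. Math. Soc. 6 (1993), 1--35.

\bibitem{ChG}
J. Cheeger and D. Gromoll, {\it On the structure of complete manifolds of nonnegative
curvature}, Ann. of Math. 96 (1972), 413--443.

\bibitem{CV}
Y. Colin de Verdi\`ere, {\it Comment rendre g\'eod\'esique une triangulation d'une
surface?}, Enseign. Math. 37 (1991), 201--212.

\bibitem{FG}
M. Freedman and D. Gabai, {\it Covering a nontaming knot by the unlink}, Algebr. Geom.
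Topol. 7 (2007), 1561--1578.

\bibitem{Ga}
D. Gabai, {\it Foliations and the topology of 3-manifolds}, J. Differential Geom. 18 (1983),
445--503.

\bibitem{HM}
O. G. Harrold and E. Moise, {\it Almost locally polyhedral spheres}, Ann. of Math. 57
(1953), 575--578.

\bibitem{He}
J. Hempel, {\it 3-Manifolds}, Ann. of Math. Studies 86, Princeton (1976).

\bibitem{He2}
J. Hempel, {\it Residual finiteness for 3-manifolds}, in Combinatorial group theory and
topology, Ann. of Math. Studies 111, Princeton (1987), 379--396.

\bibitem{Ja}
W. Jaco, {\it Lectures on three-manifold topology}, CBMS Regional Conference Series 43,
Amer. Math. Soc. (1980).

\bibitem{JS}
W. Jaco and P. Shalen, {\it Seifert fibered spaces in 3-manifolds}, Mem. Amer. Math. Soc.
220 (1979).

\bibitem{Jo}
K. Johannson, {\it Homotopy equivalences of 3-manifolds with boundaries}, Lecture Notes in
Math. 761, Springer (1979).

\bibitem{Ma}
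A. Marden, {\it The geometry of finitely generated Kleinian groups}, Ann. of Math. 99
(1974), 383--462.

\bibitem{My}
R. Myers, {\it $\mathbf{R}^2$-irreducible universal covering spaces of
$\mathbf{P}^2$-irreducible open 3-manifolds}, arXiv:math/9612215.

\bibitem{My3}
R. Myers, {\it End sums of irreducible open 3-manifolds}, Quart. J. Math. Oxford 50 (1999),
49--70.

\bibitem{My2}
R. Myers, {\it End reductions, fundamental groups, and covering spaces of irreducible open
3-manifolds}, Geom. Topol. 9 (2005), 971--990.

\bibitem{PS}
A. Petrunin and S. Stadler, {\it Metric-minimizing surfaces revisited}, Geom. Topol. 23
(2019), 3111--3139.

\bibitem{Re}
Yu. Reshetnyak, {\it Inextensible mappings in a space of curvature no greater than $K$},
Siberian Math. J. 9 (1968), 683--689.

\bibitem{Sc2}
P. Scott, {\it Finitely generated 3-manifold groups are finitely presented}, J. London Math.
Soc. 6 (1973), 437--440.

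\bibitem{Sc}
P. Scott, {\it Compact submanifolds of 3-manifolds}, J. London Math. Soc. 7 (1973), 246--250.

\bibitem{ST}
P. Scott and T. Tucker, {\it Some examples of exotic non-compact 3-manifolds}, Quart. J.
Math. Oxford 40 (1989), 481--499.

\bibitem{Si}
J. Simon, {\it Compactification of covering spaces of compact 3-manifolds}, Michigan Math. J.
23 (1976), 245--256.

\bibitem{So}
T. Soma, {\it Existence of ruled wrappings in hyperbolic 3-manifolds}, Geom. Topol. 10
(2006), 1173--1184.

\bibitem{Tu}
T. Tucker, {\it Non-compact 3-manifolds and the missing-boundary problem}, Topology 13
(1974), 267--273.

\bibitem{Wa}
F. Waldhausen, {\it On irreducible 3-manifolds which are sufficiently large}, Ann. of Math.
87 (1968), 56--88.

\end{thebibliography}
\end{document}
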